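\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Norm}[1]{\Bigl\lVert#1\Bigr\rVert}
\newcommand{\pair}[2]{\langle#1,#2\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ur}{\mathbb U}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Mol}{\mathcal M}
\newcommand{\Cl}{\mathscr C}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Banach spaces that detect precompactness]
{Banach spaces that detect precompactness of topological groups}
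\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A class of Banach spaces detects precompactness if each non-precompact
topological group acts on one of its members continuously, by affine
isometries and without fixed points. Nguyen Van Th\'e and Pestov proved that
the class of all Banach spaces does so. We show that a class closed under
finite representability does so if and only if the unit ball of $c_0$ embeds
uniformly into one of its members. The actions can be found on strictly convex
Schur spaces whose $n$-dimensional subspaces embed into $\ell^1$ with
arbitrarily slowly growing distortion, and which have cotype $q$ for all
$q>2$. This is sharp: if the isometry group of the Urysohn sphere acts
nontrivially on a Banach space, then that space fails cotype $2$, contains
$\ell^1$, and is not smooth. In particular, there is a Polish group with no
nontrivial representation on a Rosenthal space, and the unit ball of $c_0$
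embeds uniformly into no space of cotype $2$.
\end{abstract}

\maketitle

\section{Introduction}

To each class $\Cl$ of Banach spaces there corresponds a fixed point property
of topological groups: every continuous action by affine isometries on a
member of $\Cl$ is required to fix a point. For Hilbert spaces this is
property $(FH)$. Precompact groups have all of these properties, and we say
that $\Cl$ {\em detects precompactness} if no other group has the property
corresponding to $\Cl$.

Nguyen Van Th\'e and Pestov \cite{NP} raised the problem of deciding which
classes these are, and proved that the class of all Banach spaces is one of
them. (See \cite{R13} for the place of this theorem among the boundedness
properties of Polish groups.) Their actions live on Lipschitz-free spaces, and
for separable groups on the Holmes space, which contains a copy of every
separable Banach space. For second countable locally compact groups much
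better spaces are available, namely strictly convex reflexive ones, by a
theorem of Haagerup and Przybyszewska \cite{HP}. In general reflexivity has to
be given up. It follows from the work of Megrelishvili \cite{Me} and Pestov
\cite{P07} that the group $\Iso(\Ur_1)$ of isometries of the Urysohn sphere
can only act trivially on a reflexive space \cite[Cor.~3.2]{NP}.

Several results narrow the gap between these two statements. On the positive
side, one may replace the metric $d$ by $d^\alpha$, $0<\alpha<1$, in the
construction of \cite{NP}. The free space then has the Schur property
\cite{K} and the Radon--Nikod\'ym property \cite{AGPP}. Very recently Cheng
and Liu \cite{CL} proved that it has cotype $q$ for $q>2/(1-\alpha)$. Their
paper does not deal with groups, but it implies that for each fixed $q>2$ the
spaces of cotype $q$ detect precompactness. On the negative side, Glasner and
Megrelishvili asked whether every Polish group can be represented on a
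{\em Rosenthal} space, that is, one with no copy of $\ell^1$; see \cite{GM14}.
The matrix coefficients of such representations are the tame functions
\cite{GM12}, and Ibarluc\'\i a \cite{I} showed that a tame function on
$\Iso(\Ur_1)$ is constant provided it is uniformly continuous on both sides.

In this article we solve the problem of \cite{NP} for all classes closed under
finite representability. Such a class detects precompactness exactly when the
unit ball of $c_0$ embeds uniformly into one of its members. More generally,
suppose only that membership in $\Cl$ is decided by separable subspaces. Then
there is a dichotomy: either $\Cl$ detects precompactness, or all actions of
the one group $\Iso(\Ur_1)$ on members of $\Cl$ are trivial. Both statements
are contained in Theorem \ref{th:criterion}.

We also determine how close to $\ell^1$ the spaces can be taken locally. Let
$\gamma_n>1$ tend to infinity, however slowly. Every non-precompact group acts
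without fixed points on a Banach space all of whose $n$-dimensional subspaces
embed into $\ell^1$ with distortion at most $\gamma_n$
(Theorem \ref{th:main}). This space has cotype $q$ for all $q>2$ at once, has
the Schur and Radon--Nikod\'ym properties, and is locally uniformly rotund. A
single separable space of this kind serves all separable groups.

The sequence $(\gamma_n)$ cannot be bounded, cotype $2$ cannot be reached,
copies of $\ell^1$ cannot be avoided, and rotundity cannot be exchanged for
smoothness (Theorem \ref{th:no}). In particular, the question of Glasner and
Megrelishvili has a negative answer. One consequence does not mention groups.
Mendel and Naor \cite{MN} showed that $c_0$ does not embed uniformly into a
space of nontrivial type, whereas by \cite{CL} it embeds uniformly into a
space of any given cotype $q>2$. We settle the endpoint: not even the unit
ball of $c_0$ embeds uniformly into a space of cotype $2$
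(Corollary \ref{c:ball}).

The proofs are organized around seminorms on finitely supported measures that
depend only on the masses and on the distances between the atoms. Such
seminorms arise from actions of $\Iso(\Ur_1)$ and, through extreme
amenability, from uniform embeddings. The key fact is that on sets of small
diameter every nonzero seminorm of this kind dominates a multiple of the
Lipschitz-free norm (Theorem \ref{th:dom}).

\section{Preliminaries on actions, metric spaces and Banach spaces}

\subsection{Urysohn spaces}
The Urysohn space $\Ur$ is the complete separable metric space which contains
a copy of each separable metric space and is {\em ultrahomogeneous}: isometries
between its finite subsets extend to elements of $\Iso(\Ur)$. The Urysohn
sphere $\Ur_1$ has the same properties among spaces of diameter at most $1$.
Isometry groups carry the topology of pointwise convergence. We write
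$\Ur^\flat$ for the set $\Ur$ with the metric $\min\{1,d\}$.

\begin{theorem}[Pestov \cite{P02}]\label{th:ea}
Every continuous action of $\Iso(\Ur)$ on a nonempty compact Hausdorff space
has a fixed point.
\end{theorem}

\subsection{Actions}
Banach spaces are real. An {\em action} on a Banach space always means a
continuous action by affine isometries. An isometric action is continuous as
soon as the orbit maps of a dense set of points are. As in \cite{NP}, an
isometric action of $G$ on a metric space $X$ is called {\em strongly moving},
with constant $\e_0>0$, if each finite $F\subseteq X$ has a translate $gF$ at
distance at least $\e_0$ from $F$. Such an action has no fixed point.

\begin{theorem}[{\cite[Prop.~2.4, Cor.~4.4 and Sect.~6]{NP}}]\label{th:NP}
Every action of a precompact group on a Banach space has a fixed point. Every
non-precompact group has a strongly moving continuous isometric action on a
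nonempty metric space, which may be taken to be $\Ur$ if the group is
$\omega$-bounded.
\end{theorem}

Here {\em $\omega$-bounded} means that countably many translates of any
neighbourhood of the identity cover the group. Separable groups are
$\omega$-bounded.

\subsection{Classes of Banach spaces}
The {\em distortion} of a linear embedding $T$ is $\norm T\norm{T^{-1}}$. A
space $Y$ is {\em finitely representable} in $E$ if its finite-dimensional
subspaces embed into $E$ with distortions arbitrarily close to $1$, and
{\em crudely} so if they embed with bounded distortions.

All classes are closed under isometric isomorphism. A class $\Cl$ is
{\em separably determined} if a Banach space belongs to $\Cl$ exactly when all
its closed separable subspaces do. It is {\em local} if it contains every
Banach space finitely representable in one of its members. Local classes are
separably determined: since the Banach--Mazur compacta are separable, every
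Banach space is finitely representable in one of its separable subspaces.

A space has {\em cotype $q$} if, for some $C$ and all finite families of
vectors,
\[\Bigl(\sum_i\norm{v_i}^q\Bigr)^{1/q}\leq
C\Bigl(\mathbb E\Norm{\sum_i\pm v_i}^2\Bigr)^{1/2},\]
the signs being independent and uniform. This defines a local class. A space
has the {\em Schur property} if its weakly convergent sequences converge in
norm. It is {\em locally uniformly rotund} (LUR) if $v_n\to v$ whenever the
nonnegative quantity
\begin{equation}\label{eq:lur}
2\norm v^2+2\norm{v_n}^2-\norm{v+v_n}^2
\end{equation}
tends to $0$; this implies strict convexity. It is {\em smooth} if each nonzero
vector has only one norming functional. These three properties and the
Radon--Nikod\'ym property (RNP) define separably determined classes.

\begin{theorem}[{Lancien \cite{La}; see \cite[Th.~1.4]{AFGR}}]\label{th:La}
A separable Banach space with the RNP has an equivalent LUR norm invariant
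under all surjective linear isometries of the original norm.
\end{theorem}

\subsection{Molecules}
A {\em molecule} on a metric space $X$ is a finitely supported real measure
$\mu=\sum_x\mu(x)\delta_x$ of total mass $0$. Molecules form a vector space
$\Mol(X)$. We write $\pair f\mu=\sum_x\mu(x)f(x)$, and $j_\ast\mu$ for the
image of $\mu$ under a map $j$. The {\em free norm} of $\mu$ is the supremum of
$\pair f\mu$ over $1$-Lipschitz $f\colon X\to\R$. It is the largest seminorm
whose value at each $\delta_x-\delta_y$ is at most $d(x,y)$. The completion is
the Lipschitz-free space $B(X,d)$.

\begin{theorem}[{\cite[Th.~4.6]{K}, \cite[Th.~C]{AGPP}}]\label{th:K}
Let $X$ have diameter at most $1$, and let $\omega$ be a continuous increasing
concave function on $[0,1]$ with $\omega(0)=0$, $\omega(s)\geq s$, and
$\omega(s)/s\to\infty$ as $s\to0$. Then $B(X,\omega\circ d)$ has the Schur
property and the RNP.
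\end{theorem}

The Schur property is due to Kalton, and its equivalence with the RNP for free
spaces to Aliaga, Gartland, Petitjean and Proch\'azka.

We shall twice use the usual Lipschitz approximation. If
$\abs{f(x)-f(y)}\leq Ld(x,y)+b$ for all $x,y$, then
\begin{equation}\label{eq:inf}
f^L(x)=\inf_y\,\bigl(f(y)+Ld(x,y)\bigr)
\end{equation}
is $L$-Lipschitz, is nondecreasing in $L$, and satisfies
$f-b\leq f^L\leq f$.

\section{Natural seminorms}

From now on all metric spaces, apart from $\Ur$ and Banach spaces, are
nonempty and of diameter at most $1$.

\begin{definition}\label{d:nat}
A {\em natural seminorm} $N$ assigns to each metric space $X$ a seminorm on
$\Mol(X)$, also written $N$, so that
\begin{enumerate}
\item[(i)] $N(j_\ast\mu)=N(\mu)$ for every isometric embedding $j$;
\item[(ii)] $\Omega_N(s)=\sup\{N(\delta_x-\delta_y)\colon d(x,y)\leq s\}$
tends to $0$ with $s$.
\end{enumerate}
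The completion of $\Mol(X)/\ker N$ is denoted by $B_N(X)$.
\end{definition}

It is enough to define $N$ on finite spaces. In particular, an
isometry-invariant seminorm on $\Mol(\Ur_1)$ or on $\Mol(\Ur)$ satisfying (ii)
determines a natural seminorm. Indeed, one embeds the support of a molecule
into the Urysohn space in question, and by ultrahomogeneity the choice of the
embedding does not matter.

Let $c_N$ be the value of $N(\delta_x-\delta_y)$ when $d(x,y)=1$. To any two
points one can add a third at distance $1$ from both, whence
\begin{equation}\label{eq:bound}
\Omega_N\leq 2c_N.
\end{equation}
Thus $N\neq0$ if and only if $c_N>0$. By (ii), $B_N(X)$ is separable when $X$
is.

\begin{lemma}\label{l:sep}
Every separable subspace of $B_N(X)$ embeds linearly and isometrically into
$B_N(\Ur_1)$.
\end{lemma}

\begin{proof}
It lies in $B_N(X_0)$ for a countable $X_0\subseteq X$, and $X_0$ embeds into
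$\Ur_1$.
\end{proof}

\begin{example}
For $t\geq1$ put
\[K_t(\mu)=\max\{\pair f\mu\colon f\colon X\to[0,1]
\text{ is $t$-Lipschitz}\}.\]
Such functions extend from subsets, so $K_t$ is natural. It is the free norm
of the metric $\min\{1,td\}$, it is nondecreasing in $t$, and
$K_t(\mu)\leq\frac12\sum_x\abs{\mu(x)}$. In particular, $K_1$ is the free norm
of $d$.
\end{example}

The next statement is proved in the same way as \cite[Th.~5.7]{NP}.

\begin{proposition}\label{p:act}
Let $N$ be a natural seminorm with $N\geq cK_1$, $c>0$. Every non-precompact
group $G$ has a strongly moving action with bounded orbits on some $B_N(X)$.
If $G$ is $\omega$-bounded, one can take $X=\Ur^\flat$.
\end{proposition}

\begin{proof}
Take the $G$-space $X$ of Theorem \ref{th:NP} and truncate its metric at $1$.
The action remains strongly moving, with a constant $\e_0\leq1$. Fix $o\in X$
and set
\[g\cdot\mu=g_\ast(\mu+\delta_o)-\delta_o.\]
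By (i) these maps are affine isometries, and by (ii) the orbit maps of
molecules are continuous. So we get an action on $B_N(X)$. The orbit of $0$,
hence every orbit, is bounded by (\ref{eq:bound}).

Given finitely many molecules, let $F$ consist of $o$ and their supports, and
choose $g$ with $d(F,gF)\geq\e_0$. The function $f=\min\{\e_0,d(\cdot,F)\}$
equals $0$ on $F$ and $\e_0$ on $gF$. For any $\mu,\nu$ among the given
molecules we get
\[N(g\cdot\mu-\nu)\geq c\pair f{g\cdot\mu-\nu}=c\e_0.\]
By density, the action on $B_N(X)$ is strongly moving with constant $c\e_0/2$.
\end{proof}

Up to a change of scale, the hypothesis of this proposition is automatic.

\begin{theorem}\label{th:dom}
Let $N$ be a nonzero natural seminorm, and let $\rho\in(0,1]$ satisfy
$\Omega_N(\rho)\leq c_N/4$. Then $N\geq\frac12c_NK_1$ on $\Mol(X)$ whenever
$X$ has diameter at most $\rho$.
\end{theorem}

\begin{proof}
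Put $c=c_N/2$. We may assume that $X$ is finite. The torus
$T=(\R/2\rho\Z)^X$ with the maximum metric has diameter $\rho$, and
$x\mapsto(d(x,y))_{y\in X}$ is an isometric embedding of $X$ into it. So we
regard $X$ as a subset of $T$. Equip $Z=[0,2]\times T$ with the metric
\[d\bigl((s,k),(s',k')\bigr)=\max\bigl\{\min\{1,\abs{s-s'}\},\,d(k,k')\bigr\}.\]
By the Hahn--Banach theorem there is a linear functional $\phi$ on $\Mol(Z)$
with $\abs\phi\leq N$ and $\phi(\delta_{(1,0)}-\delta_{(0,0)})=c_N$. The
function $F(z)=\phi(\delta_z-\delta_{(0,0)})$ satisfies $F(0,0)=0$,
$F(1,0)=c_N$, and
\begin{equation}\label{eq:F}
\abs{\pair F\nu}\leq N(\nu),\qquad\nu\in\Mol(Z).
\end{equation}
In particular $\abs{F(z)-F(z')}\leq\Omega_N(d(z,z'))$, so $F$ is continuous.
With $dk$ the Haar probability measure on $T$, define
\[\Psi(a)=\int_a^{a+1}\int_TF(s,k)\,dk\,ds,\qquad 0\leq a\leq\rho.\]
For such $a$ and every $k$, the point $(a,k)$ is within $\rho$ of $(0,0)$, and
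$(a+1,k)$ is within $\rho$ of $(1,0)$. Therefore
\[\Psi'(a)=\int_T\bigl(F(a+1,k)-F(a,k)\bigr)\,dk
\geq c_N-2\Omega_N(\rho)\geq c.\]

Let $f\colon X\to\R$ be $1$-Lipschitz. After subtracting a constant, $f$ takes
values in $[0,\rho]$. Since $\Psi'\geq c$, the equation
\[\Psi(h(x))=\Psi(0)+cf(x)\]
defines a $1$-Lipschitz function $h\colon X\to[0,\rho]$. Hence, for each
$(s,k)\in[0,1]\times T$, the map $x\mapsto(s+h(x),k+x)$ is an isometric
embedding of $X$ into $Z$. By (i) and (\ref{eq:F}),
\[N(\mu)\geq\sum_x\mu(x)F(s+h(x),k+x),\qquad\mu\in\Mol(X).\]
Integrating over $s$ and $k$, and using that $\mu$ has total mass zero, we
obtain
\[N(\mu)\geq\sum_x\mu(x)\Psi(h(x))=c\pair f\mu.\qedhere\]
\end{proof}

\begin{corollary}\label{c:dom}
For every nonzero natural seminorm $N$ there are a natural seminorm $N'$ and
$c>0$ such that $N'\geq cK_1$ and $B_{N'}(\Ur_1)$ is linearly isometric to a
subspace of $B_N(\Ur_1)$.
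\end{corollary}

\begin{proof}
Define $N'$ on $(X,d)$ to be $N$ on $(X,\rho d)$. Take $c=\rho c_N/2$ and use
Lemma \ref{l:sep}.
\end{proof}

\section{Fixed point-free actions on spaces close to $\ell^1$}

Fix a sequence $\gamma=(\gamma_n)_{n\geq1}$ with $\gamma_n>1$ and
$\gamma_n\to\infty$. Let $\Cl_\gamma$ be the class of Banach spaces $E$ such
that
\begin{enumerate}
\item[(a)] for each $n$, every $n$-dimensional subspace of $E$ embeds into
$\ell^1$ with distortion at most $\gamma_n$;
\item[(b)] $E$ has cotype $q$ for every $q>2$;
\item[(c)] $E$ is LUR and has the Schur property and the RNP.
\end{enumerate}

We build members of $\Cl_\gamma$ from weighted sums of the norms $K_t$. Cheng
and Liu \cite{CL} use such sums for snowflakes, and deduce their cotype bound
from an inequality between two different scales $t$. The scheme here is the
same, but the inequality between scales is a factorization through $\ell^1$.

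\begin{lemma}\label{l:factor}
Let $0<\theta<1$, and let $r=r(n)$ be such that the unit sphere of every
$n$-dimensional normed space has a $(1-\theta)$-net of at most $r$ points. For
every $n$-dimensional $V\subseteq\Mol(X)$ and every $t\geq1$ there is a linear
map $S\colon V\to\ell^1(\{0,1\}^r)$ with
\[\theta K_t(\mu)\leq\norm{S\mu}\leq K_{rt}(\mu),\qquad\mu\in V.\]
\end{lemma}

\begin{proof}
Norming the points of a net in the unit sphere of $(V,K_t)$, we find
$t$-Lipschitz functions $f_1,\dots,f_r\colon X\to[0,1]$ with
$\max_i\pair{f_i}\mu\geq\theta K_t(\mu)$ on $V$. Let $P_x$ be the product
probability measure on $\{0,1\}^r$ under which the $i$-th coordinate is $1$
with probability $f_i(x)$. Put $S\mu=\frac12\sum_x\mu(x)P_x$. This measure has
total mass zero, so
\[\norm{S\mu}=\max_{A\subseteq\{0,1\}^r}\sum_x\mu(x)P_x(A).\]
Changing one factor at a time gives
$\abs{P_x(A)-P_y(A)}\leq\sum_i\abs{f_i(x)-f_i(y)}$. Thus $x\mapsto P_x(A)$ is
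$rt$-Lipschitz with values in $[0,1]$, which proves the upper bound. If $A$ is
the set where the $i$-th coordinate is $1$, then $P_x(A)=f_i(x)$, which proves
the lower bound.
\end{proof}

Decreasing $\gamma$, we may assume that $\gamma_n\leq2+\log n$. Choose
$\theta\in(0,1)$ with $\theta^{-4}\leq\min_n\gamma_n$, and let $m(n)$ be the
largest integer with
\[\theta^{-m(n)-3}\leq\gamma_n.\]
Then $m(n)\geq1$, and $m$ takes each value only finitely often. So we can
choose recursively $1=t_0<t_1<\cdots$ such that, for all $i,j,n$,
\begin{equation}\label{eq:t}
\theta t_{j+1}\geq2t_j,\qquad t_{i+j}\geq t_it_j,\qquad t_{m(n)}\geq r(n).
\end{equation}
Define
\[N_0=\sum_{j\geq0}\theta^jK_{t_j},\qquad
\omega(s)=\sum_{j\geq0}\theta^j\min\{1,t_js\}.\]
The function $\omega$ satisfies the hypotheses of Theorem \ref{th:K}, and
$N_0(\delta_x-\delta_y)=\omega(d(x,y))$. Hence $N_0$ is a natural seminorm,
and $N_0\geq K_1$.

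\begin{lemma}\label{l:local}
Every $n$-dimensional subspace $V$ of $(\Mol(X),N_0)$ embeds into $\ell^1$
with distortion at most $\theta^{-m(n)-1}$.
\end{lemma}

\begin{proof}
Let $S_j$ be given by Lemma \ref{l:factor} for $t=t_j$, and let
$S\mu=(\theta^jS_j\mu)_{j\geq0}\in\ell^1$. With $m=m(n)$ we have
$r(n)t_j\leq t_{j+m}$ by (\ref{eq:t}). Therefore
\[\theta N_0(\mu)\leq\norm{S\mu}\leq\sum_{j\geq0}\theta^jK_{t_{j+m}}(\mu)
\leq\theta^{-m}N_0(\mu).\qedhere\]
\end{proof}

The following is a standard interpolation argument; compare
\cite[Lemma~2.2]{CL}.

\begin{lemma}\label{l:free}
The space $B_{N_0}(X)$ is isomorphic to $B(X,\omega\circ d)$.
\end{lemma}

\begin{proof}
By maximality, the free norm of $\omega\circ d$ dominates $N_0$. Conversely,
let $f$ be $1$-Lipschitz for $\omega\circ d$. We have
$\omega(s)\leq L_js+b_j$, where
\[L_j=\sum_{i\leq j}\theta^it_i\leq2\theta^jt_j,\qquad
b_j=\frac{\theta^{j+1}}{1-\theta}.\]
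The functions $f_j=f^{L_j}$ of (\ref{eq:inf}) increase to $f$, and $f_0$ is
$1$-Lipschitz. For $j\geq1$ the difference $f_j-f_{j-1}$ is
$4\theta^jt_j$-Lipschitz with values in $[0,b_{j-1}]$. Thus
\[\pair f\mu=\pair{f_0}\mu+\sum_{j\geq1}\pair{f_j-f_{j-1}}\mu
\leq\frac4{1-\theta}\sum_{j\geq0}\theta^jK_{t_j}(\mu).\qedhere\]
\end{proof}

\begin{proposition}\label{p:good}
There is a natural seminorm $N\geq K_1$ such that $B_N(X)\in\Cl_\gamma$ for
every $X$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:free} and Theorem \ref{th:K}, the separable space
$B_{N_0}(\Ur_1)$ has the Schur property and the RNP. Let $\abs{\,\cdot\,}$ be
the norm on it given by Theorem \ref{th:La}. Put
$N=(N_0^2+\e\abs{\,\cdot\,}^2)^{1/2}$, with $\e>0$ so small that
$N_0\leq N\leq\theta^{-1}N_0$. The quantity (\ref{eq:lur}) for $N$ is at least
$\e$ times that for $\abs{\,\cdot\,}$, so $N$ is LUR. Being invariant under
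$\Iso(\Ur_1)$, it determines a natural seminorm, which again lies between
$N_0$ and $\theta^{-1}N_0$. By Lemma \ref{l:sep}, every $B_N(X)$ has
property (c).

By Lemma \ref{l:local}, the $n$-dimensional subspaces of $(\Mol(X),N)$ embed
into $\ell^1$ with distortion at most $\theta^{-m(n)-2}$. A small perturbation
of a basis embeds any $n$-dimensional subspace of $B_N(X)$ into $(\Mol(X),N)$
with distortion at most $\theta^{-1}$. This gives (a).

Finally, let $\norm{v_1}\geq\dots\geq\norm{v_n}$ in $B_N(X)$, and let $C$ be a
cotype $2$ constant of $\ell^1$. Applying (a) to the span of $v_1,\dots,v_k$,
and then Jensen's inequality, we get
\[\sqrt k\,\norm{v_k}\leq\Bigl(\sum_{i\leq k}\norm{v_i}^2\Bigr)^{1/2}
\leq C(2+\log k)\Bigl(\mathbb E\Norm{\sum_{i\leq n}\pm v_i}^2\Bigr)^{1/2}.\]
Since $\sum_kk^{-q/2}(2+\log k)^q<\infty$ for $q>2$, (b) follows.
\end{proof}

Propositions \ref{p:good} and \ref{p:act}, together with the first assertion
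of Theorem \ref{th:NP}, prove our first main result. It strengthens both
\cite[Th.~5.8]{NP} and the existence of a single separable test space from
\cite[Th.~6.1]{NP}.

\begin{theorem}\label{th:main}
Let $\gamma_n>1$ and $\gamma_n\to\infty$. The following are equivalent for a
topological group $G$.
\begin{enumerate}
\item $G$ is not precompact.
\item $G$ acts without fixed points on a member of $\Cl_\gamma$.
\item $G$ has a strongly moving action with bounded orbits on a member
of~$\Cl_\gamma$.
\end{enumerate}
One separable member of $\Cl_\gamma$ serves in {\rm(2)} and {\rm(3)} for all
$\omega$-bounded, in particular all separable, non-precompact groups. \qed
\end{theorem}

\section{Urysohn sphere and the unit ball of $c_0$}

We now describe two sources of natural seminorms. The first relies on
extending an action to the left completion of the group, as in
\cite[Sect.~7]{NP}.

\begin{proposition}\label{p:fromaction}
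If $\Iso(\Ur_1)$ acts nontrivially on a Banach space $E$, then $B_N(\Ur_1)$ is
linearly isometric to a subspace of $E$ for some nonzero natural seminorm $N$.
\end{proposition}

\begin{proof}
Let $G=\Iso(\Ur_1)$, and let $\xi\in E$ be a point not fixed by $G$. By
continuity at the identity, for each $\e>0$ there are a finite
$A\subseteq\Ur_1$ and $\eta>0$ such that, for $g,h\in G$,
\begin{equation}\label{eq:uc}
\max_{a\in A}d(ga,ha)<\eta\ \Longrightarrow\
\norm{g\xi-h\xi}=\norm{h^{-1}g\xi-\xi}\leq\e.
\end{equation}
By ultrahomogeneity, $G$ is dense in the set $\Emb(\Ur_1)$ of isometric
self-embeddings with the pointwise topology. As $E$ is complete,
$g\mapsto g\xi$ extends to a continuous map $\sigma\mapsto\xi_\sigma$ on
$\Emb(\Ur_1)$. It satisfies the analogue of (\ref{eq:uc}), and
$g\xi_\sigma=\xi_{g\sigma}$.

Let $Z$ be a separable metric space, let
$\sigma_1,\dots,\sigma_k\colon\Ur_1\to Z$ be isometric embeddings, and let
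$\sum_ia_i=0$. We claim that the number
\begin{equation}\label{eq:indep}
\Norm{\sum_ia_i\xi_{\iota\sigma_i}}
\end{equation}
is the same for all isometric embeddings $\iota\colon Z\to\Ur_1$. Indeed, it
does not change when $\iota$ is replaced by $g\iota$, because $g$ acts as an
affine isometry and $\sum_ia_i=0$. Any other embedding is a pointwise limit of
the maps $g\iota$, so the claim follows by continuity.

For a separable $X$, take $Z=\Ur_1\times X$ with the maximum metric, put
$\sigma_x(u)=(u,x)$, and define
\[N(\mu)=\Norm{\sum_x\mu(x)\xi_{\iota\sigma_x}},\qquad\mu\in\Mol(X).\]
The claim gives condition (i) of Definition \ref{d:nat}. Condition (ii)
follows from (\ref{eq:uc}), since $d(\iota\sigma_xa,\iota\sigma_ya)=d(x,y)$
for all $a$. By its definition, $B_N(\Ur_1)$ embeds isometrically into $E$.

To see that $N\neq0$, take $X=\{x,y\}$ with $d(x,y)=1$, and let $g\in G$. The
map acting as $g$ on $\Ur_1\times\{x\}$ and as the identity on
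$\Ur_1\times\{y\}$ is an isometry of $Z$. Precomposing $\iota$ with it, we
find
\[\norm{\xi_{\iota\sigma_xg}-\xi_{\iota\sigma_y}}
=\norm{\xi_{\iota\sigma_x}-\xi_{\iota\sigma_y}}=c_N.\]
Now apply the claim with $Z=\Ur_1$, comparing the identity with the embedding
$\iota\sigma_x$. This yields
\[\norm{g\xi-\xi}=\norm{\xi_{\iota\sigma_xg}-\xi_{\iota\sigma_x}}\leq2c_N.\]
Since some $g$ moves $\xi$, we conclude that $c_N>0$.
\end{proof}

A {\em uniform embedding} is a uniformly continuous injection whose inverse is
uniformly continuous. Making such embeddings equivariant by averaging is an
idea of Aharoni, Maurey and Mityagin \cite{AMM}. It was applied to the Urysohn
space by Pestov \cite{P08} and to amenable groups by Rosendal \cite{R17}.
Averaging replaces the target $E$ by a space of $E$-valued functions. We use
Theorem \ref{th:ea} instead, which keeps the finite-dimensional structure
of~$E$.

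\begin{proposition}\label{p:fromball}
If the unit ball of $c_0$ embeds uniformly into a Banach space $E$, then
$B_N(\Ur_1)$ is finitely representable in $E$ for some nonzero natural
seminorm $N$.
\end{proposition}

\begin{proof}
Every separable metric space has a bi-Lipschitz embedding into $c_0$ \cite{A}.
So $\Ur^\flat$ has one into the unit ball, and by composition we get a uniform
embedding $\varphi\colon\Ur\to E$. It is bounded, as is any uniformly
continuous map on a ball. Let $\Omega$ be its modulus of continuity, and let
$c>0$ be such that $\norm{\varphi(x)-\varphi(y)}\geq c$ when $d(x,y)=1$.

Let $P$ be the closure in $\R^{\Mol(\Ur)}$ of the set of seminorms
\[p_g(\mu)=\Norm{\sum_x\mu(x)\varphi(gx)},\qquad g\in\Iso(\Ur).\]
It is compact by Tychonoff's theorem. Each $p\in P$ is a seminorm with
$p(\delta_x-\delta_y)\leq\Omega(d(x,y))$, and with
$p(\delta_x-\delta_y)\geq c$ when $d(x,y)=1$. The group $\Iso(\Ur)$ acts on
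$P$ by $(gp)(\mu)=p(g^{-1}_\ast\mu)$. This action is jointly continuous,
because
\begin{align*}
\abs{(gp)(\mu)-(hp')(\mu)}\leq{}&
\sum_x\abs{\mu(x)}\,\Omega\bigl(d(g^{-1}x,h^{-1}x)\bigr)\\
&+\abs{p(h^{-1}_\ast\mu)-p'(h^{-1}_\ast\mu)}.
\end{align*}
Theorem \ref{th:ea} provides an invariant $p\in P$. It determines a natural
seminorm $N$ with $c_N\geq c$.

A finite-dimensional subspace of $\Mol(\Ur_1)/\ker N$ is isometric to $(V,p)$
for a finite-dimensional $V\subseteq\Mol(\Ur)$ on which $p$ is a norm. The
seminorms $p_g$ are equicontinuous on $V$, so some of them approximate $p$
uniformly on its unit sphere. Hence $(V,p)$ embeds into $E$ with distortion
arbitrarily close to $1$. By perturbation, the same is true for
finite-dimensional subspaces of the completion $B_N(\Ur_1)$.
\end{proof}

Here is our second main result.

\begin{theorem}\label{th:criterion}
The following are equivalent for a separably determined class $\Cl$ of Banach
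spaces.
\begin{enumerate}
\item $\Cl$ detects precompactness.
\item $\Iso(\Ur_1)$ acts nontrivially on a member of $\Cl$.
\item $B_N(\Ur_1)\in\Cl$ for some nonzero natural seminorm $N$.
\item Every non-precompact group has a strongly moving action with bounded
orbits on a member of $\Cl$, and one separable member serves all the
$\omega$-bounded ones.
\end{enumerate}
If $\Cl$ is local, they are also equivalent to the following.
\begin{enumerate}
\setcounter{enumi}{4}
\item The unit ball of $c_0$ embeds uniformly into a member of $\Cl$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2). The group $\Iso(\Ur_1)$ is not precompact, since it acts
transitively on $\Ur_1$, which is not totally bounded. An action without fixed
points is nontrivial.

(2)$\Rightarrow$(3). This is Proposition \ref{p:fromaction}.

(3)$\Rightarrow$(4). By Corollary \ref{c:dom} we may assume that $N\geq cK_1$
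with $c>0$. By Lemma \ref{l:sep} all the spaces $B_N(X)$ belong to $\Cl$.
Apply Proposition \ref{p:act}.

(4)$\Rightarrow$(1). A strongly moving action has no fixed point.

(3)$\Rightarrow$(5). Assume again that $N\geq cK_1$. Let $X$ be the unit ball
of $c_0$ with the metric $\frac12\norm{x-y}$. Then $B_N(X)\in\Cl$, and
$x\mapsto\delta_x-\delta_0$ is a uniform embedding, since
$c\,d(x,y)\leq N(\delta_x-\delta_y)\leq\Omega_N(d(x,y))$.

(5)$\Rightarrow$(3). For local $\Cl$ this is Proposition \ref{p:fromball}.
\end{proof}

\section{Nonexistence of nontrivial affine isometric actions}

\begin{theorem}\label{th:no}
Suppose that $\Iso(\Ur_1)$ acts nontrivially on a Banach space $E$. Then
\begin{enumerate}
\item $E$ contains an isomorphic copy of $\ell^1$;
\item $E$ is not smooth;
\item $E$ does not have cotype $2$.
\end{enumerate}
Consequently, neither the Rosenthal spaces, nor the smooth spaces, nor the
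spaces of cotype $2$ detect precompactness, even among Polish groups.
\end{theorem}

\begin{proof}
By Proposition \ref{p:fromaction}, Corollary \ref{c:dom} and
Lemma \ref{l:sep}, there is a natural seminorm $N\geq cK_1$, $c>0$, such that
every separable subspace of every $B_N(X)$ embeds isometrically into $E$.

(1) Let $X$ be an infinite set with all nonzero distances equal to $1$. Then
$K_1(\mu)=\frac12\sum_x\abs{\mu(x)}$ and $cK_1\leq N\leq c_NK_1$. So $B_N(X)$
is the hyperplane of vectors with sum zero in $\ell^1(X)$, under an equivalent
norm. For countable $X$ it is isomorphic to $\ell^1$.

(2) Take $X$ as in (1), but uncountable. If $E$ were smooth, so would be
$B_N(X)$. This contradicts a theorem of Day \cite{D}, which in our symmetric
situation has a short proof. The dual of $B_N(X)$ consists of the bounded
functions on $X$ modulo constants. The unique norming functional of a nonzero
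vector is invariant under the transpositions of points outside its support, so
it is constant off a countable set. By the Bishop--Phelps theorem, functions
constant off a countable set would be dense in the dual. But they do not
approximate the indicator of an uncountable set with uncountable complement.

(3) Let $X=[0,1]^n$ with the maximum metric and Lebesgue measure. Put
$\varphi(x)=\delta_x-\delta_0$ and $w_j(x)=2x_j-1$. The map $\varphi$ is
continuous, and we can define
\[v_j=\int_Xw_j(x)\varphi(x)\,dx\in B_N(X),\qquad1\leq j\leq n.\]
Pairing with the $j$-th coordinate function is a functional of norm at most
$1/c$ on $B_N(X)$. Its value at $v_j$ is $\int_0^1(2s-1)s\,ds=1/6$. Hence
$\norm{v_j}\geq c/6$.

Let $\phi$ be a functional of norm one on $B_N(X)$, and let
$f=\phi\circ\varphi$. Fix $\eta\in(0,1)$ and put $L=2c_N/\eta$. By
(\ref{eq:bound}),
\[\abs{f(x)-f(y)}\leq Ld(x,y)+\Omega_N(\eta).\]
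So $u=f^L$ from (\ref{eq:inf}) is $L$-Lipschitz, and
$\abs{f-u}\leq\Omega_N(\eta)$. As we use the maximum metric,
$\sum_j\abs{\partial_ju}\leq L$ almost everywhere. Integration by parts gives
\[\sum_j\Bigl|\int_Xuw_j\Bigr|
=\sum_j\Bigl|\int_Xx_j(1-x_j)\,\partial_ju\Bigr|\leq\frac L4.\]
The functions $w_j$ are orthogonal in $L^2(X)$ and have norm at most $1$, so
\[\sum_j\Bigl|\int_X(f-u)w_j\Bigr|\leq\sqrt n\,\Omega_N(\eta).\]
Adding the two estimates and taking the supremum over $\phi$, we get
\[\Norm{\sum_j\pm v_j}\leq\sqrt n\,\Omega_N(\eta)+\frac{c_N}{2\eta}\]
for every choice of signs. If $E$ had cotype $2$ with constant $C$, then
\[\frac c6\leq C\Bigl(\Omega_N(\eta)+\frac{c_N}{2\eta\sqrt n}\Bigr)\]
for all $n$ and $\eta$. Letting $n\to\infty$ and then $\eta\to0$ gives a
contradiction.
\end{proof}

A space whose finite-dimensional subspaces embed into $\ell^1$ with bounded
distortions has cotype $2$. Hence Theorem \ref{th:main} fails for every bounded
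sequence $\gamma$. Applied to linear actions, Theorem \ref{th:no} answers the
question of Glasner and Megrelishvili.

\begin{corollary}
Every strongly continuous representation of the Polish group $\Iso(\Ur_1)$ by
linear isometries of a Banach space not containing $\ell^1$ is trivial. \qed
\end{corollary}

\begin{corollary}\label{c:ball}
The unit ball of $c_0$ does not embed uniformly into any Banach space of
cotype $2$. For every $\gamma$ as in Theorem \ref{th:main}, it embeds
uniformly into a separable member of $\Cl_\gamma$.
\end{corollary}

\begin{proof}
The spaces of cotype $2$ form a local class, so the first statement follows
from Theorems \ref{th:criterion} and \ref{th:no}. For the second, use
$x\mapsto\delta_x-\delta_0$ as in the proof of Theorem \ref{th:criterion},
with $N$ from Proposition \ref{p:good}.
\end{proof}

We can now say exactly which finite-dimensional structure can be excluded from
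the spaces acted upon.

\begin{corollary}\label{c:forbid}
Let $Y$ be a separable Banach space. The class of spaces in which $Y$ is not
crudely finitely representable detects precompactness if and only if $Y$ is
not isomorphic to a subspace of $L^1[0,1]$.
\end{corollary}

\begin{proof}
A separable space embeds isomorphically into $L^1[0,1]$ if and only if it is
crudely finitely representable in $\ell^1$ \cite[Sect.~7]{LP}. If $Y$ is such
a space, the members of the class do not contain $\ell^1$, and
Theorem \ref{th:no} applies. Otherwise, let $D_n$ be the infimum of those $D$
for which all subspaces of $Y$ of dimension at most $n$ embed into $\ell^1$
with distortion at most $D$. The numbers $D_n$ are finite, nondecreasing and
unbounded. Put $\gamma_n=2\sqrt{D_n}$. If $Y$ were crudely finitely
representable in a member of $\Cl_\gamma$, then $D_n/\gamma_n$ would be
bounded, which it is not. So the class contains $\Cl_\gamma$, and
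Theorem \ref{th:main} applies.
\end{proof}

One case outside the local theory is left open. For a separable $Y$, consider
the class of spaces containing no isomorphic copy of $Y$. By
Theorem \ref{th:no} it does not detect precompactness if $Y$ embeds into
$\ell^1$. By Theorem \ref{th:main} and Corollary \ref{c:forbid} it does if $Y$
lacks the Schur property, or lacks the RNP, or does not embed into $L^1[0,1]$.
We have not decided what happens for the remaining subspaces of $L^1[0,1]$.

\end{document}
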